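\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mo}{\mathcal O}
\newcommand{\au}{\mathrm{Aut}_{\QQ}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\title[Surfaces with numerically trivial automorphisms]{The structure of surfaces of general type with numerically trivial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a minimal complex surface of general type with large $\chi(\mo_S)$, and suppose that the group $\au(S)$ of automorphisms acting trivially on $H^*(S,\QQ)$ is nontrivial. We prove that either $\au(S)$ acts along the fibers of a fibration of bounded genus, or it has order two and $S$ is built, by a fiber product or its twisted form, from double covers of surfaces of Kodaira dimension at most zero. Nothing is assumed about the order of the group, the irregularity or the canonical system. As a consequence, the automorphism group of any surface of general type with large covering gonality acts faithfully on cohomology.
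\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a smooth complex projective surface $S$, let $\au(S)$ be the group of numerically trivial automorphisms, those acting as the identity on $H^*(S,\QQ)$. The problem of deciding which surfaces of general type have $\au(S)\neq1$ goes back to Peters \cite{Pet79}. Cai \cite{Cai04} proved that $|\au(S)|\le4$ when $\chi(\mo_S)>188$; for small invariants the order can be $192$ \cite{CF26}. The surfaces themselves have been described in the following situations.
\begin{itemize}[leftmargin=*]
\item If $q(S)\ge3$ the group is trivial. If $q(S)=2$ it has order at most two, and the surfaces with an involution in it are understood \cite{CLZ13,Liu18}.
\item If $S$ has a fibration of genus $2$ and $\chi(\mo_S)\geq 5$, there is a classification \cite{Cai07}.
\item If $|\au(S)|=4$, then $S$ is isogenous to a product provided that $q(S)=1$ \cite{CL18}, or that $q(S)=0$, $K_S$ is ample and $\chi(\mo_S)\ge56$ \cite{CL24}.
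\end{itemize}
The method of \cite{Cai04,CL24} is to find a fibration of small genus on the quotient surface, whose slope is small when the group is large. It does not reach the basic case of a single involution. There the quotient may have birational canonical map, and fibrations of small genus need not exist. In this paper we treat all nontrivial groups.

We need one construction. Let $S'\to Z'\to Z$ be double covers of normal projective surfaces, where $Z'=Z\sqcup Z$ is allowed, and let $\sigma'$ be the involution of $S'$ over $Z'$. The \emph{Weil restriction} of $S'$ is the normal cover $X\to Z$ of degree $4$ whose points over a general $z\in Z$ are the choices of one point of $S'$ over each of the two points of $Z'$ above $z$. Changing both choices defines an involution of $X$. If $Z'=Z\sqcup Z$, then $S'=S_1\sqcup S_2$ and $X$ is the normalization of $S_1\times_ZS_2$.

\begin{thm}\label{main}
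There are constants $N$ and $g_0$ with the following property. Let $S$ be a minimal surface of general type with $\chi(\mo_S)\ge N$ and $G:=\au(S)\ne1$. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $S$ has a fibration of genus at most $g_0$ all of whose fibers are $G$-invariant.
\item $G$ has order two, and $S$ is $G$-equivariantly birational to the Weil restriction of a tower $S'\to Z'\to Z$ in which $\kappa(Z)\le0$, $\kappa(Z')\le0$, and $\sigma'$ acts trivially on $\IH^*(S',\QQ)$.
\end{enumerate}
\end{thm}

Both alternatives reduce $S$ to small data. In (i), the part of the cohomology of the fibers that is moved by $G$ has nontrivial local monodromy at no more than $4g_0$ points (Proposition~\ref{prym}). In (ii), each component of $S'$ has $p_g\le1$. The construction in (ii) has a converse (Proposition~\ref{weil}), and Section~\ref{sec:ex} shows that (ii) cannot be omitted.

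Recall that the covering gonality of $S$ is the least gonality of a curve through a very general point.

\begin{cor}\label{cor}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is a constant $c$ such that $\au(S)=1$ for every minimal surface of general type with covering gonality greater than $c$.
\item Consider a sequence of minimal surfaces of general type with $\au(S)\ne1$ and $\chi(\mo_S)\to\infty$. If the least genus of a fibration on $S$ tends to infinity, then $K_S^2/\chi(\mo_S)\to8$.
\end{enumerate}
\end{cor}

The surfaces in (a) are thus rigidified in the sense of Catanese. If moreover $K_S$ is ample, their Kuranishi and Teichm\"uller spaces agree locally \cite[Theorem~45]{Cat11}.

Theorem~\ref{main} has limits. We do not compute $N$, we do not list the data occurring in (i) and (ii), and we do not decide whether these automorphisms can be smoothly isotopic to the identity.

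The Lefschetz formulas show that the minimal model $T$ of $S/G$ satisfies $K_T^2\le4\chi(\mo_T)$, with a correction term coming from the branch curve (Lemma~\ref{key}). Most of the paper is spent on the following tool.

\begin{thm}\label{tool}
There is a constant $N'$ such that every minimal surface $T$ of general type with $K_T^2\le4\chi(\mo_T)$ and $\chi(\mo_T)\ge N'$ has a fibration of genus at most $25$ or an involution $\tau$ with $\kappa(T/\tau)\le0$. Along a sequence of such surfaces on which the least genus of a fibration tends to infinity, $K_T^2/\chi(\mo_T)\to4$.
\end{thm}

This is an asymptotic form of Reid's conjecture on surfaces with $K^2<4\chi$ \cite{Re79,Re90}, extended to the line $K^2=4\chi$. Its closest predecessors are Xiao's theorem on hyperelliptic surfaces \cite{X87b}, the work of Lu and Zuo on fibrations of low slope \cite{LZ18,LZ15}, and the classification of irregular surfaces on the Severi line \cite{BPS16}. As Reid proposed, we study the quadrics containing the canonical image. Section~\ref{sec:points} proves a first order statement in the higher Castelnuovo theory of Eisenbud and Harris \cite{Har82}, using Koszul cycles \cite{Gr84} and symmetric position as in \cite{Pe08}. We apply it to canonical curves with a common multiple point. Counting leading monomials, as for Newton--Okounkov bodies \cite{KK12}, then turns the resulting first order thickening of $T$ into an involution.

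The counting is prepared in Section~\ref{sec:local}, and Theorem~\ref{tool} is proved in Sections~\ref{sec:nofib} and~\ref{sec:fib}. Section~\ref{sec:main} contains the proofs of Theorem~\ref{main} and Corollary~\ref{cor}.

\medskip\noindent{\bf Notation and Conventions.}
We work over $\CC$.
\begin{itemize}[leftmargin=*]
\item A fibration is a morphism onto a smooth curve with connected fibers. Its genus is that of a general fiber. The least genus of a fibration is $\infty$ if there is none.
\item The invariants $\kappa$, $p_g$, $q$ of a normal surface are those of a resolution, and $\IH^*$ is intersection cohomology.
\item For spaces $U,V$ of functions or sections, $UV$ is the span of all products.
\item We use freely the inequalities $2p_g-4\le K^2\le9\chi$ for minimal surfaces of general type, and Castelnuovo's inequality $K^2\ge3p_g-7$ when the canonical map is birational \cite{Be79,BHPV04}.
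\end{itemize}

\section{Quadrics through points in symmetric position}\label{sec:points}

Let $\Gamma$ be a finite set. A subspace of $\CC^\Gamma$ is \emph{uniform} if its restriction to every subset of $\Gamma$ has maximal rank.

\begin{lem}\label{cast}
Let $X,Y,L\subset\CC^\Gamma$ be nonzero uniform subspaces.
\begin{enumerate}
\item $\dim XY\ge\min\{|\Gamma|,\dim X+\dim Y-1\}$.
\item If a linear form $\sum\lambda_p\,\mathrm{ev}_p$ with all $\lambda_p\neq0$ vanishes on $XYL$, then $\dim X+\dim Y+\dim L\le|\Gamma|+1$.
\end{enumerate}
\end{lem}
\begin{proof}
This is Castelnuovo's argument. Some element of $X$ vanishes on any given $\dim X-1$ points and not at a given further point. Multiply such elements.
\end{proof}

We say that $V\subset\CC^\Gamma$ is in \emph{symmetric position} if $(\Gamma,V)$ is the general member of a family for which the variety of members together with an ordering of $\Gamma$ is irreducible. A dimension computed from an ordering of $\Gamma$ and from general auxiliary choices is then independent of the ordering. In particular $V$ is uniform. So is any subspace of $\CC^F$, for $F\subset\Gamma$, that is constructed from $F$ and general choices without singling out a point of $F$.

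\begin{prop}\label{tangent}
Let $V\subset\CC^\Gamma$ be in symmetric position, and put $d=|\Gamma|$, $n=\dim V$, $b=2\lceil\sqrt d\,\rceil$. Suppose that $d<4(n-b)$ and that a form $\sum\lambda_p\,\mathrm{ev}_p$ with all $\lambda_p\ne0$ vanishes on $V^3$. Then for each $p\in\Gamma$ there is $\varphi\in V^\vee$, not proportional to $\mathrm{ev}_p$, such that
\[
\sum v_iv_i'=0\text{ on }\Gamma\quad\Longrightarrow\quad\sum\bigl(v_i(p)\varphi(v_i')+v_i'(p)\varphi(v_i)\bigr)=0 .
\]
\end{prop}

\begin{proof}
Choose $F\subset\Gamma$ with $p\in F$ and $f:=|F|=n-b$. Then $3f\le d<4f$ by Lemma~\ref{cast}. Let $W\subset V$ be the $b$-dimensional space of functions vanishing on $F$, and let $A\subset W$ be a general subspace of dimension $a\ge2$.

For $q\in\Gamma\setminus F$, evaluation at $q$ is a nonzero form on $A$. Let $A_q$ be its kernel and $\iota_q$ the contraction with it. Define the Koszul cycles
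\[
C_j(A)=\{\alpha\in\Lambda^jA\otimes V\mid\iota_q\alpha(q)=0\text{ for all }q\in\Gamma\setminus F\},
\]
and let $E_j\subset\bigoplus_{p\in F}\Lambda^jA$ be the space of their values on $F$. We have $E_0=\CC^F$ and $E_a=0$. Let $\Omega_p(A)\subset A$ be the space of values of $C_1(A)$ at $p$. Steps 1--3 show that $\Omega_p(A)$ is a hyperplane of $A$.

\smallskip\emph{Step 1: two consequences of the relation on $V^3$.}
The wedge product of three cycles of total degree $a$ vanishes outside $F$, because $\Lambda^aA_q=0$. Hence
\begin{equation}\label{cb}
\sum_{p\in F}\lambda_p\,\alpha(p)\wedge\beta(p)\wedge\gamma(p)=0\qquad(\alpha\in E_i,\ \beta\in E_j,\ \gamma\in E_k,\ i+j+k=a).
\end{equation}

Next let $\rho_j$ be the rank of the map $\Lambda^jA\otimes V\to\bigoplus_{q\notin F}\Lambda^{j-1}A_q$ whose kernel is $C_j(A)$. Let $j+j'=a+1$. The spaces $\Lambda^{j-1}A_q$ and $\Lambda^{j'-1}A_q$ are dual, with values in $\Lambda^{a-1}A_q\cong\Lambda^aA$. Under this pairing $\iota_q\omega$ and $\iota_q\omega'$ give $\omega\wedge\iota_q\omega'$. This is linear in the form $\mathrm{ev}_q|_A$, so it equals $y(q)$ for some $y\in A$ independent of $q$. As $y$ vanishes on $F$, we have $\sum_{q\notin F}\lambda_q\,y(q)v(q)v'(q)=0$ for $v,v'\in V$. The two images are therefore orthogonal, and $\rho_j+\rho_{j'}\le\binom{a-1}{j-1}(d-f)$.

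A cycle vanishing on $F$ lies in $\Lambda^jA\otimes W$, so $\dim E_j\ge\binom ajf-\rho_j$. Thus
\begin{equation}\label{low}
\dim E_j+\dim E_{j'}\ge\Bigl(\tbinom aj+\tbinom a{j'}\Bigr)f-\tbinom{a-1}{j-1}(d-f)\qquad(j+j'=a+1).
\end{equation}

\smallskip\emph{Step 2: the cases $a=2,3$.}
By \eqref{low}, $\dim E_{a-1}\ge4f-d>0$ in both cases. By symmetry $E_{a-1}$ has a nonzero value at each point of $F$. Since $E_0=\CC^F$, relation \eqref{cb} with degrees $(0,1,a-1)$ holds point by point, so $\Omega_p(A)\ne A$. For $a=2$ it follows that $\Omega_p(A)$ is a line. For every $a$, the space $\Omega_p(A)$ then meets a general $2$-dimensional subspace of $A$, and so has codimension at most one.

\smallskip\emph{Step 3: induction on $a$.}
Let $a\ge4$ be minimal with $\Omega_p(A)=A$. This equality then holds for all $p\in F$. For general hyperplanes $A',A''\subset A$ we have $\Omega_p(A'\cap A'')=\Omega_p(A')\cap A''$, by inclusion and dimension. Hence $H_p:=\Omega_p(A')+\Omega_p(A'')$ is a hyperplane of $A$. For a third general hyperplane $A'''$, the space $\Omega_p(A''')$ is spanned by its two distinct hyperplanes $\Omega_p(A')\cap A'''$ and $\Omega_p(A'')\cap A'''$. So $H_p$ contains $\Omega_p$ of every general proper subspace of $A$, and it depends only on $A$ and $p$.

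The contraction of a cycle by $\xi\in A^\vee$ is a cycle for $\ker\xi$. So for $j\ge2$ all $(j-1)$-fold contractions of a value of $C_j(A)$ at $p$ lie in $H_p$. That is,
\[
E_j\subset\bigoplus_{p\in F}\Lambda^jH_p\qquad(j\ne1).
\]
Let $L\neq 0$ be the image of $E_1$ in $\bigoplus A/H_p$, and let $E_1'$ be the kernel. Apply \eqref{cb} with a general element of $E_1$ as one factor. Its value at each $p$ lies outside $H_p$, so it defines perfect pairings, and
\begin{equation}\label{up}
\dim E_j+\dim E_k\le\tbinom{a-1}jf\qquad(j+k=a-1,\ \ j,k\ne1).
\end{equation}

Put $e_1=\min\{\dim E_1,(a-1)f\}$. We claim that
\begin{equation}\label{up1}
e_1+\dim E_{a-2}\le(a-1)f+1 .
\end{equation}
This is clear if $E_{a-2}=0$. Otherwise take a general flag in $A$. It induces a flag in each $H_p$ and the dual flag in $\Lambda^{a-2}H_p\cong H_p^\vee$. Let $X_i$ and $Y_i$, for $1\le i\le a-1$, be the corresponding graded pieces of $E_1'$ and $E_{a-2}$. Together with $L$, they are uniform subspaces of sums of lines indexed by $F$. Each $X_i$ is nonzero, because $E_1'$ contains the values of the $1$-cycles of all general proper subspaces of $A$. By \eqref{cb} and Lemma~\ref{cast},
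\[
\dim L+\dim X_i+\dim Y_i\le f+1\quad\text{whenever }Y_i\ne0 .
\]
This occurs for some $i$, and $\dim X_i+\dim Y_i\le f$ for all $i$. Summing gives \eqref{up1}.

Since $d\ge3f$, inequality \eqref{low} for $j=1$ remains true with $e_1$ in place of $\dim E_1$. Adding the inequalities \eqref{low}, and then \eqref{up} and \eqref{up1}, we obtain
\[
2^{a-2}(5f-d)\le e_1+\sum_{j\ne1}\dim E_j\le2^{a-2}f+1 .
\]
This contradicts $d<4f$. In particular $\Omega_p(W)\neq W$.

\smallskip\emph{Step 4: passage from $W$ to $V$.}
Complete $F$ to a set of $n$ points, with $p$ first and the $b$ new points last. Let $x_0,\dots,x_{n-1}$ be the dual basis of $V$. The last $b$ elements span $W$, and $V_p=\langle x_1,\dots,x_{n-1}\rangle$ is the kernel of $\mathrm{ev}_p$.

Consider the products $x_ix_j$ with $1\le i<j$. Let $Q_k$ be the span of those involving one of the last $k$ indices. For a remaining index $i$, let $\epsilon_k$ be the rank modulo $Q_k$ of the products involving $i$ and another remaining index. By symmetry it does not depend on $i$, and any $\epsilon_k$ of these products are independent modulo $Q_k$. The $\epsilon_k$ are nonincreasing with sum at most $d$, so $\epsilon_k\le k$ for $k=b/2$. Hence all these products lie in $Q_{2k}=Q_b\subset WV_p$.

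Suppose that $x_0V_p\subset V_p^2$. For $y\in W$ the function $x_0y$ vanishes at the $n$ chosen points. It is therefore a combination of the $x_ix_j$ with $1\le i<j$, and so $x_0y=\sum y_lv_l$ with $y_l\in W$ and $v_l\in V_p$. Then $y\otimes x_0-\sum y_l\otimes v_l$ is a cycle with value $y$ at $p$. This contradicts $\Omega_p(W)\ne W$.

So $\{v\in V_p\mid x_0v\in V_p^2\}$ is a proper subspace of $V_p$. Any nonzero $\varphi$ vanishing on it and on $x_0$ has the required property.
\end{proof}

\section{Local behavior of canonical forms}\label{sec:local}

In this section and the next, $T$ runs through a sequence of minimal surfaces of general type with $K_T^2\le4\chi(\mo_T)$ and $r:=p_g(T)\to\infty$. The symbols $O$ and $o$ refer to this sequence, and we pass to subsequences without comment. We have
\begin{equation}\label{five}
2r-4\le K_T^2\le4r+4,\qquad h^0(2K_T)\le5r+5 .
\end{equation}
We assume:
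\begin{itemize}
\item[$(*)$] for some fixed $c>0$, no $T$ has a fibration of genus at most $c\sqrt r$.
\end{itemize}
A subspace of $H^0(K_T)$ is called \emph{large} if its codimension is $o(r)$.

\begin{lem}\label{mult}
A nonzero canonical form vanishes to order $O(\sqrt r)$ at a general point of $T$.
\end{lem}
\begin{proof}
Let $C$ be an irreducible curve with multiplicity $m\geq1$ at a very general point. Then $C^2\ge m(m-1)$ by \cite{EL93}. If $C^2>0$, then $C^2\geq m^2/2$, and the Hodge index theorem gives $K_TC\ge m\sqrt{K_T^2/2}$. If $C^2=0$, then $m=1$ and $C$ is a fiber of a fibration, so $(*)$ applies. In both cases $K_TC\ge c_1m\sqrt r$ for a fixed $c_1>0$. Sum over the components of a canonical divisor and use \eqref{five}.
\end{proof}

On a small open set with coordinates $x_1,x_2$ we regard forms as functions. Order $\ZZ^2$ first by $|a|=a_1+a_2$ and then by $a_1$. The \emph{leading exponent} of a function at a point is the least exponent in its Taylor series.

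We also use expressions $u+\eps u'$, where $u,u'$ are functions and $\eps^2=0$. Given $w\in\ZZ^2$, assign weight $a$ to $x^a$ and weight $b+w$ to $\eps x^b$. The \emph{initial space} of a finite-dimensional space $\mathcal V$ of such expressions is the span of the lowest weight parts of its elements. It has the same dimension as $\mathcal V$.

\begin{lem}\label{deriv}
At a general point, the initial space is stable under $\partial/\partial x_1$ and $\partial/\partial x_2$.
\end{lem}
\begin{proof}
Near a general point, the elements of weight at least $a$ at $z$ form a holomorphic bundle. Let $v_z$ be a section of it. In the identity
\begin{equation}\label{chain}
\Bigl(\frac{\partial v_z}{\partial z_i}\Bigr)(z+x)=\frac{\partial}{\partial z_i}\bigl(v_z(z+x)\bigr)-\frac{\partial}{\partial x_i}\bigl(v_z(z+x)\bigr),
\end{equation}
the first term on the right has weight at least $a$. So the lowest weight part of $\partial v_z/\partial z_i\in\mathcal V$ is minus the derivative of that of $v_z$, whenever this derivative is nonzero.
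\end{proof}

A \emph{staircase} is a subset of $\ZZ_{\ge0}^2$ closed under decreasing a coordinate. By Lemmas~\ref{mult} and~\ref{deriv}, the leading exponents of a subspace of $H^0(K_T)$ at a general point form a staircase inside a square of side $O(\sqrt r)$. All staircases below lie in such a square. For $P\subset\ZZ^2$, let $P^\circ$ be the set of points whose neighbors at sup-distance at most $3$ all lie in $P$.

\begin{lem}\label{bm}
Let $P$ be a staircase or a difference of two staircases. Then $|P\setminus P^\circ|=O(\sqrt r)$. Fix $\eta>0$ and suppose that $|P|\ge\eta r$.
\begin{enumerate}
\item For $X\subset\ZZ^2$ with $\eta r\le|X|=O(r)$, we have $|P^\circ+X|\ge(\sqrt{|P|}+\sqrt{|X|})^2-O(\sqrt r)$.
\item If $P$ is a staircase, it contains all $a\geq 0$ with $|a|\le c_2\sqrt r$, for a fixed $c_2>0$.
\end{enumerate}
\end{lem}
\begin{proof}
The boundary of $P$ has length $O(\sqrt r)$. For (1), note that $P^\circ$ contains $P^{\circ\circ}+\{0,1\}^2$, and apply the Brunn--Minkowski inequality to the unions of unit squares based at $P^{\circ\circ}$ and at $X$. For (2), a staircase not containing $(h,h)$ has $O(h\sqrt r)$ elements.
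\end{proof}

In particular a large subspace separates jets of order $c_2\sqrt r$ at a general point.

\section{Surfaces without a fibration of small genus}\label{sec:nofib}

\begin{prop}\label{inv}
Under the assumptions of Section~\ref{sec:local}, $T$ has an involution $\tau$ with $p_g(T/\tau)=o(r)$, and $K_T^2\ge4r-o(r)$.
\end{prop}

The main point is to find a large subspace that does not define a birational map. If there is none, then after passing to a subsequence we may assume:
\begin{itemize}
\item[$(\dagger)$] every large subspace defines a birational map, for $r$ large.
\end{itemize}
In the next three subsections we derive a contradiction from $(\dagger)$.

\subsection{Pencils with a multiple base point}
Let $U$ be a large subspace and $z\in T$ a general point. Write $U[m]$ for the forms in $U$ vanishing to order at least $m$ at $z$. Let $T_0\to T$ resolve the base locus of $U$, and let $M$ be the moving part on $T_0$.

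\begin{lem}\label{fat}
Let $k=o(\sqrt r)$ be a positive integer and $\Pi\subset U[3k]$ a general $2$-dimensional subspace. The base scheme of $\Pi$ on $T_0\setminus\{z\}$ is a reduced set $\Gamma$ of general points, and:
\begin{enumerate}
\item $|\Gamma|\le K_T^2-9k^2$, and $U[2k]|_\Gamma$ is in symmetric position;
\item the only elements of $U$ vanishing on $\Gamma$ are those of $\Pi$;
\item a linear form with nonzero coefficients vanishes on $(U[2k]|_\Gamma)^3$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $m=3k$. We first show that $z$ is the only base point of $U[m]$ on $T_0$. Otherwise there is a second base point $z'$, depending holomorphically on $z$ in a small open set. Evaluation at $z'$ vanishes on $U[m]$, so $v(z')=(Dv)(z)$ for all $v\in U$, where $D$ is a nonzero differential operator of order less than $m$. Its order is positive by $(\dagger)$. The product $Dv\cdot Dv'$ depends only on $vv'$, so $U^2$ is isomorphic to the span of the pairs $(vv',Dv\cdot Dv')$.

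Let $\partial^w$ be the largest monomial occurring in $D$, and let $P$ be the set of leading exponents $a$ of $U$ with $a_1\ge w_1$ and $a_2\ge w_2$. Then $|P|=r-o(r)$. If $v$ has leading term $x^a$ with $a\in P$, then $Dv$ has leading term $\gamma(a)x^{a-w}$ up to a fixed nonzero factor, where $\gamma(a)=a!/(a-w)!$. Choose a unit vector $e=e_i$ with $w_i>0$. Since $\gamma$ is strictly log-concave in the direction $e$, the numbers $\gamma(a+te)\gamma(a'-te)$ for $t=-1,0,1$ are not all equal when $a,a'\in P^\circ$. Give the second component of a pair the shift $2w$ in weight. The initial space of the pairs then has dimension two in every weight belonging to $P^\circ+P^\circ$. By Lemma~\ref{bm}, $\dim U^2\ge8r-o(r)$, which contradicts \eqref{five}.

As $U$ separates $m$-jets at $z$, the system $U[m]$ is free on the blow-up of $z$, with self-intersection $M^2-m^2$. It is birational by $(\dagger)$. Bertini's theorem and the uniform position principle \cite{Har82} give the first assertion and (1).

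Let $a_1,a_2$ be a basis of $\Pi$. Their initial forms at $z$ are coprime of degree $m$, so the local ideal $(a_1,a_2)$ contains $\mathfrak m_z^{2m-1}$. The divisor $K_{T_0}-M$ is effective and avoids $\Gamma\cup\{z\}$. So each $y\in U^3$ defines a section of $K_{T_0}+2M$, and the residues of $y/(a_1a_2)$ on $\Gamma\cup\{z\}$ sum to zero. For $y\in U[2k]^3$ the residue at $z$ vanishes. This proves (3).

If $s\in U$ vanishes on $\Gamma$, then the residue of $sy/(a_1a_2)$ at $z$ vanishes for all $y\in U^2$. Since $U^2$ separates $2m$-jets, local duality gives $s\in(a_1,a_2)$ near $z$, and so $s\in U[m]$. A general linear section of codimension two of a nondegenerate surface spans its linear space. Hence $s\in\Pi$.
\end{proof}

\subsection{A first order thickening}
Apply Lemma~\ref{fat} to $U=H^0(K_T)$ with $k=\lfloor r^{1/3}\rfloor$, and put $V=U[2k]$. The space $V|_\Gamma=V/\Pi$ has dimension $n=r-k(2k+1)-2$, and
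\[
4n-|\Gamma|\ge k^2-4k-12 .
\]
This is much larger than $\sqrt r$, so Proposition~\ref{tangent} applies.

At $p\in\Gamma$ we obtain a linear form on $V$ that vanishes on $\Pi$. Since $\Pi$ gives local coordinates at $p$, this form is not a combination of $\mathrm{ev}_p$ and first derivatives at $p$. The point $p$ is general. Letting it vary in a small open set, we obtain a linear map $\partial$ from the large subspace $V$ to holomorphic functions with two properties:
\begin{itemize}[leftmargin=*]
\item $\Phi(vv')=v\,\partial v'+v'\,\partial v$ is a well-defined linear map on $V^2$;
\item $\partial$ is not the restriction of a differential operator of order at most one.
\end{itemize}
Thus $V^2$ is isomorphic to $\mathcal V^2$, where $\mathcal V=\{v+\eps\,\partial v\mid v\in V\}$.

\begin{lem}\label{four}
There is a large subspace $U\subset V$ with $\dim U^2\le4r+o(r)$.
\end{lem}
\begin{proof}
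Work at a new general point. Two filtrations of a vector space have a common adapted basis. So we can choose a basis of $V$ for which the leading exponents $a(v)$ of the elements $v$ are distinct, and so are the leading exponents $b(v)$ of the nonzero $\partial v$. Put $w(v)=a(v)-b(v)$, or $-\infty$ if $\partial v=0$. Call $v$ \emph{exceptional} if $|w(v)|\ge2$. There is an exceptional element, since otherwise the value of $\partial v$ at a point would depend only on the $1$-jet of $v$.

Fix $w\in\ZZ^2$ with $|w|\ge2$, and put
\[
P=\{a(v)\mid w(v)\le w\},\quad P_1=\{a(v)\mid w(v)=w\},\quad R=\{b(v)\mid w(v)>w\}.
\]
The initial space of $\mathcal V$ has the basis
\[
x^a+\gamma(a)\,\eps x^{a-w}\quad(a\in P),\qquad\eps x^b\quad(b\in R),
\]
where $\gamma(a)\ne0$ exactly for $a\in P_1$. By Lemma~\ref{deriv}, the sets $P$, $P\setminus P_1$ and $R$ are staircases. By the same lemma, the quotient of $\gamma(a)$ by $a!/(a-w)!$ takes the same value at adjacent points of $P_1$. Let $\nu$ be the number of monomials $\eps x^s$ in the square of the initial space. Then
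\begin{equation}\label{layers}
5r+5\ge\dim V^2\ge|P+P|+\nu,\qquad\nu\ge|P+R| .
\end{equation}

\smallskip\emph{Step 1: we also have $\nu\ge|P_1^\circ+P^*|$, where $P^*=P_1^\circ\cup(P\setminus P_1)^\circ$.}
Let $a\in P_1^\circ$ and $a'\in P^*$. It suffices to show that $\gamma(a+u)+\gamma(a'-u)$ is not constant for $u\in\{0,1,2\}^2$, because the difference of two such products is then a multiple of $\eps x^{a+a'-w}$.

Suppose it is constant and $w_i\ne0$. The first differences of $\gamma$ in the direction $e_i$ are nonzero on $P_1$, so $a'\in P_1^\circ$ as well. The ratio of two consecutive first differences is a positive number of the form $1+(w_i-1)/l$ with $l>0$. Constancy requires such a ratio near $a$ to be the inverse of one near $a'$. This forces $w_i=1$.

Thus $w=(1,1)$, and our function is
\[
c(a_1+u_1)(a_2+u_2)+c'(a_1'-u_1)(a_2'-u_2),\qquad c\ne0 .
\]
Constancy gives $c'=-c$ and $a_2+a_2'=0$, which is absurd.

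\smallskip\emph{Step 2: there are $o(r)$ exceptional elements.}
Otherwise there are at least $\eta r$, for a fixed $\eta>0$ that we may take small. Let $w$ be the $\lceil\eta r\rceil$-th largest of the $w(v)$, counted with multiplicity. Then $|P|\ge(1-\eta)r-o(r)$, and one of $R$, $P_1$ has at least $\eta r/2$ elements. By \eqref{layers}, Step~1 and Lemma~\ref{bm},
\[
5\ge4(1-\eta)+\bigl(\sqrt{1-\eta}+\sqrt{\eta/2}\bigr)^2 .
\]
This is false for small $\eta$.

\smallskip\emph{Step 3: the exceptional elements satisfy $|b(v)|=o(\sqrt r)$.}
Take $w$ with $|w|=2$ that is smaller than $w(v)$ for every exceptional $v$. Then $R$ corresponds to the exceptional elements, $P$ to the others, and $|P|=r-o(r)$. Let $t=\max_{b\in R}|b|$. The staircase $R$ contains a segment of length at least $t/2$ on a coordinate axis, and $P$ has at least $c_2\sqrt r$ nonempty rows and columns. So $|P+R|\ge|P|+c_2t\sqrt r/2$. Since $|P+P|\geq4r-o(r)$, inequality \eqref{layers} gives $t=o(\sqrt r)$.

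\smallskip\emph{Step 4: $\partial$ has order at most one on a large subspace.}
For $j>t$ and $z$ near our point, put
\[
N_j(z)=\{v\in V\mid\ord_zv\ge j+1,\ \ord_z\partial v\ge j\}.
\]
This space is spanned by the non-exceptional basis elements with $|a(v)|\ge j+1$. By Step~3 and Lemma~\ref{bm}, for $j=t+1$ and $j=t+2$ the Taylor term of degree $j+1$ gives an isomorphism
\begin{equation}\label{jets}
N_j/N_{j+1}\cong\Sym^{j+1}\CC^2 .
\end{equation}

For $j\le t$, define $N_j$ by descending induction as the sheaf generated by $N_{j+1}$ and the first derivatives in $z$ of its sections. By \eqref{chain}, its sections still satisfy $\ord_zv\ge j+1$ and $\ord_z\partial v\ge j$, and the map in \eqref{jets} is onto. On the other hand, differentiation gives a surjection
\[
(N_{j+1}/N_{j+2})^{\oplus2}\to N_j/N_{j+1}.
\]
Mixed partial derivatives commute, so its kernel contains a copy of $N_{j+2}/N_{j+3}$. The target therefore has rank at most $2(j+3)-(j+4)=j+2$. So \eqref{jets} holds for all $j\geq-1$, and $N_{-2}=N_{-1}$.

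Thus $N_{-1}$ is stable under differentiation, which means that it is a constant subspace $U\subset V$. Its dimension is $|P|=r-o(r)$. If $v\in U$ and $\ord_zv\ge2$, then $v\in N_1(z)$ and $\partial v(z)=0$. Hence $\partial$ agrees on $U$ with an operator of order at most one.

\smallskip
Subtract this operator from $\partial$. The map $\Phi$ remains well defined, $\partial U=0$, and $\partial v_0\ne0$ for some $v_0\in V$. Now $\Phi$ vanishes on $U^2$ and is injective on $v_0U$. So $\dim U^2\le\dim V^2-\dim U\le4r+o(r)$.
\end{proof}

\subsection{The contradiction}
Let $U$ be as in Lemma~\ref{four} and put $n=\dim U$. Choose $k\to\infty$ with $k=o(\sqrt r)$ and $\dim U^2\le4n+k^2$, and take $\Pi$ and $\Gamma$ from Lemma~\ref{fat}. We count three independent parts of $U^2$.
\begin{itemize}[leftmargin=*]
\item $U^2$ maps onto the jets of order less than $4k$ at $z$, a space of dimension $2k(4k+1)$.
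\item The kernel contains $\Pi\cdot U[k]$. This space vanishes on $\Gamma$, and has dimension $2\dim U[k]-1$ because $\Pi$ has no fixed curve on $T_0$.
\item The kernel also contains $U[2k]^2$. By Lemmas~\ref{fat} and~\ref{cast}, its restriction to $\Gamma$ has dimension at least $2(\dim U[2k]-2)-1$.
\end{itemize}
Adding up, $\dim U^2\ge4n+3k^2-k-6$. This is a contradiction, so $(\dagger)$ is false.

\subsection{Proof of Proposition~\ref{inv}}
We now have a large subspace $U$ whose map is not birational. Since $U$ separates $1$-jets at a general point, the map has finite degree $\delta\ge2$ onto a surface $\Sigma$, and $\delta\deg\Sigma\le K_T^2$.

Let $P$ be the staircase of $U$. The dimension of $U^m$ is at least the number of sums of $m$ elements of $P$. This number is asymptotic to $m^2$ times the area of the convex hull of $P$ (see \cite{KK12}). Hence $\deg\Sigma\ge2|P^\circ|=2r-o(r)$. It follows that $\delta=2$ and $K_T^2\ge4r-o(r)$.

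Let $\tau$ be the resulting involution and $Z=T/\tau$. The space $U$ spans a line over $\CC(Z)$. This line is $\tau$-stable because $U\cap\tau^*U\ne0$. So $U$ lies in an eigenspace of $\tau$. If $U$ were invariant, the canonical map of $Z$ would be birational, and Castelnuovo's inequality would give $K_T^2\ge2(3\dim U-7)$. This contradicts \eqref{five}. So $U$ is anti-invariant and $p_g(Z)=o(r)$. \qed

\section{Surfaces with a fibration of small genus}\label{sec:fib}

The next lemma is a variant of results of Lu and Zuo \cite{LZ18,LZ15}, and its proof is their method. For a fibration $f\colon T\to B$ of genus $g$ we put
\[
K_f^2=K_T^2-8(g-1)(g(B)-1),\qquad\chi_f=\chi(\mo_T)-(g-1)(g(B)-1).
\]

\begin{lem}\label{slope}
Let $f\colon T\to B$ be a relatively minimal fibration of genus $g\ge2$. Then either $T$ has a birational involution over $B$ whose quotient has fiber genus $\gamma<(g-1)/4$, or
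\[
K_f^2\ge\frac{9(g-1)}{2g+3}\,\chi_f .
\]
\end{lem}
\begin{proof}
Let $\mathcal E_1\subset\dots\subset\mathcal E_l$ be the Harder--Narasimhan filtration of $f_*\omega_f$, with ranks $r_i$ and slopes $\mu_1>\dots>\mu_l\ge0$. Put $t_i=\mu_i-\mu_{i+1}$ with $\mu_{l+1}=0$, so that $\chi_f=\sum r_it_i$. On a general fiber $\mathcal E_i$ defines a linear system. Let $d_i$ be the degree of its moving part and $\theta_i$ the dimension of its square. Xiao's inequalities \cite{X87a} give
\[
K_f^2\ge\sum2d_it_i,\qquad K_f^2\ge(2g-2)\mu_1 .
\]
The bundle $f_*\omega_f^2$ is nef of degree $K_f^2+\chi_f$, and the image of $\Sym^2\mathcal E_i$ in it has minimal slope at least $2\mu_i$. So $K_f^2+\chi_f\ge\sum2\theta_it_i$. Averaging,
\[
K_f^2\ge\sum(\theta_i+d_i-r_i/2)\,t_i .
\]

Assume that there is no involution as in the statement. We claim that $\theta_i+d_i\ge5r_i-5$. This is clear if $r_i=1$. Otherwise let the system map the fiber with degree $\delta$ onto a curve of degree $e$ and geometric genus $\gamma$. By the lemmas of Castelnuovo and Clifford,
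\[
\theta_i\ge r_i+\min\{e,2r_i-3\},\qquad e\ge\min\{2r_i-2,\,r_i+\gamma-1\},\qquad d_i\geq2r_i-2 .
\]
If $e\ge2r_i-3$, which is the case when $\delta=1$, the claim follows. If $\delta\ge3$, it follows from $\theta_i\ge2r_i-1$ and $d_i\ge3r_i-3$. In the remaining case $\delta=2$ and $e\ge r_i+\gamma-1$. Then $2e\le2g-2\le8\gamma$ gives $r_i\le3\gamma+1$, and $\theta_i+d_i\ge r_i+3e\ge5r_i-4$.

We conclude that $K_f^2\ge\frac92\chi_f-5\mu_1$. The bound on $\mu_1$ finishes the proof.
\end{proof}

\begin{lem}\label{lef}
Let $\tau$ be an involution of a minimal surface $T$ of general type, with quotient $\pi\colon T\to Z$. Then
\[
K_T\cdot\pi^*K_Z\le K_T^2-4\chi(\mo_T)+8\chi(\mo_Z).
\]
\end{lem}
\begin{proof}
Let $R$ be the fixed curve and $k$ the number of isolated fixed points. The holomorphic Lefschetz formula reads $k-K_TR=8\chi(\mo_Z)-4\chi(\mo_T)$, and $\pi^*K_Z=K_T-R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tool}]
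Take a sequence of surfaces with $K_T^2\le4\chi(\mo_T)$ and $\chi(\mo_T)\to\infty$. Let $r=p_g(T)$, and let $g$ be the least genus of a fibration on $T$. After passing to a subsequence, either $(*)$ holds or $g=o(\sqrt r)$. In the second case the slope inequality $K_f^2\ge(4-4/g)\chi_f$ of \cite{X87a} gives
\begin{equation}\label{xiao}
K_T^2\ge(4-4/g)\chi(\mo_T)-8g .
\end{equation}
Together with Proposition~\ref{inv}, this proves the last assertion.

Now suppose that $g\ge26$ throughout. We claim that $T$ has an involution whose quotient $Z$ either is not of general type or has $p_g(Z)=o(r)$. Under $(*)$ this is Proposition~\ref{inv}. Suppose $g=o(\sqrt r)$. The slope bound in Lemma~\ref{slope} would give $K_T^2\ge\frac{45}{11}\chi(\mo_T)-8g$, which is too large. So there is an involution with $g\ge4\gamma+2$. If $\gamma\le1$ we are done. Otherwise each fiber imposes at most $\gamma$ conditions on $|K_Z|$, so some canonical divisor of $Z$ contains $p_g(Z)/\gamma-1$ fibers or more. By Lemma~\ref{lef},
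\[
(8\gamma+2)\bigl(p_g(Z)/\gamma-1\bigr)\le8p_g(Z)+8 .
\]
Hence $p_g(Z)=O(\gamma^2)=o(r)$, which proves the claim.

Let $Z_0$ be a minimal model of $Z$. If $\kappa(Z)\geq1$, then by Lemma~\ref{lef} the pull-back of $K_{Z_0}$ has degree at most $8\chi(\mo_Z)$ against $K_T$.

If $Z$ is of general type, the Hodge index theorem gives $2K_{Z_0}^2K_T^2\le64\chi(\mo_Z)^2$. Since $K_{Z_0}^2\ge\chi(\mo_Z)/3$, we get $K_T^2\le96\chi(\mo_Z)=o(r)$, which is absurd.

If $\kappa(Z)=1$, the canonical bundle formula gives $K_{Z_0}\equiv\theta F$ with $F$ an elliptic fiber, $\theta>0$ and $\theta\ge\chi(\mo_Z)/6$. The induced fibration on $T$ then has $K_T$-degree at most $48$, hence genus at most $25$. This is again a contradiction. So $\kappa(Z)\le0$.
\end{proof}

\section{Surfaces of general type with $\au(S)\ne1$}\label{sec:main}

Let $S$ be a minimal surface of general type with $G=\au(S)\ne1$ and $\chi=\chi(\mo_S)$ large. By \cite{CLZ13}, $q(S)\le2$. Let $T$ be the minimal model of $S/G$ and $\psi\colon S\dashrightarrow T$ the induced map. Then $T$ has the same $p_g$, $q$ and $\chi$ as $S$, so $\kappa(T)\ge1$.

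We compute intersections on a resolution of $\psi$, and write $P=\psi^*K_T$. The difference $K_S-P$ is effective (see \cite[Section~3]{CLZ13}). Therefore
\begin{equation}\label{vol}
|G|K_T^2=P^2\le K_SP\le K_S^2\le9\chi .
\end{equation}

\subsection{Fibrations}

\begin{lem}\label{pull}
Fix $g\geq1$, and let $\chi$ be large compared with $g$. A fibration $T\to B$ of genus $g$ pulls back to a fibration of $S$ of genus at most $9g/2+1$, whose fibers are $G$-invariant.
\end{lem}
\begin{proof}
Some canonical form on $T$ vanishes on $k=\lceil p_g/g\rceil-1$ general fibers $F$. So $k\,K_S\cdot\psi^*F\le9\chi$ by \eqref{vol}, and $K_S\cdot\psi^*F\le9g$ for large $\chi$. By the Hodge index theorem the pencil has no base points on $S$.

Let $S\to\widetilde B\to B$ be its Stein factorization. Since $g(\widetilde B)\le2$, the preimage of the $k$ chosen points of $B$ is a very ample divisor on $\widetilde B$. Its sections are contained in $H^0(K_S)$, up to a common factor. The group $G$ fixes their ratios, so it acts trivially on $\widetilde B$, and $\widetilde B=B$.
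\end{proof}

\begin{prop}\label{prym}
Let $f\colon S\to B$ be a fibration of genus $g$ with $G$-invariant fibers. Let $\mathbb V$ be the complement of the $G$-invariants in $R^1f_*\QQ$ over the smooth locus of $f$. Then $g(B)\le1$, and $\mathbb V$ has nontrivial local monodromy at no more than $4g$ points.
\end{prop}
\begin{proof}
We have $\mathbb V\ne0$ because $g\ge2$. By the decomposition theorem $\IH^*(B,\mathbb V)$ is a summand of $H^*(S,\QQ)$ without $G$-invariants, so it is zero. The vanishing of its Euler characteristic says that the codimensions of the local monodromy invariants sum to $(2-2g(B))\operatorname{rk}\mathbb V$.
\end{proof}

\subsection{The case $|G|=2$}
Let $G=\langle\sigma\rangle$ with fixed curve $D$, and assume that $\kappa(T)=2$. Let $\Delta_T\subset T$ be the branch curve of the quadratic extension $\CC(S)/\CC(T)$.

\begin{lem}\label{key}
We have $K_T^2+K_T\Delta_T\le4\chi$ and $0\le D(K_S-D)\le8\chi-2K_T^2$.
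\end{lem}
\begin{proof}
The Lefschetz formulas give $K_S^2=8\chi+D^2$ (see \cite[Section~2]{CL24}). Put $h=D(K_S-D)$. Let $\widetilde S$ be the blow-up of the isolated fixed points and $\widetilde T=\widetilde S/\sigma$. The class $K_{\widetilde T}$ pulls back to $K_S-D$. Hence
\[
K_T^2\ge K_{\widetilde T}^2=\tfrac12(K_S-D)^2=4\chi-h .
\]
Moreover $K_S-D=P+E$ with $E$ effective and $PE=0$. The $(-2)$-curves of $\widetilde T$ have degree zero against $K_T$, so $PD=K_T\Delta_T$. Therefore
\[
2K_T^2+K_T\Delta_T=K_SP\le K_S(K_S-D)=8\chi-h .
\]
The two displayed inequalities give the first assertion. They also give $4\chi-K_T^2\le h\le8\chi-2K_T^2$, which is the second.
\end{proof}

\begin{prop}\label{weil}
Let $X$ be the Weil restriction of a tower $S'\to Z'\to Z$. The anti-invariant parts of $\IH^*(X,\QQ)$ and $\IH^*(S',\QQ)$ are isomorphic. Consequently the involution of $X$ is numerically trivial on the minimal resolution if and only if $\sigma'$ acts trivially on $\IH^*(S',\QQ)$ and each exceptional curve is invariant.
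\end{prop}
\begin{proof}
Over a general point of $Z$, denote the points of $S'$ by $\pm s_1,\pm s_2$. The odd functions on these four points, and the odd functions on the four choices $(\pm s_1,\pm s_2)$, both form the standard representation of the monodromy group of signed permutations. So both anti-invariant parts equal $\IH^*(Z,\mathbb L)$ for one local system $\mathbb L$ of rank two. The cohomology of a resolution is the sum of $\IH^*(X,\QQ)$ and the span of the exceptional curves.
\end{proof}

\begin{prop}\label{tower}
Suppose that $T$ has an involution $\tau$ such that $Z=T/\tau$ has $\kappa(Z)\le0$. If $\chi$ is large, then either $T$ has a fibration of genus at most $673$, or alternative (ii) of Theorem~\ref{main} holds.
\end{prop}
\begin{proof}
Write $\CC(S)=\CC(T)(\sqrt\phi)$. After multiplying $\phi$ by a square, we may assume that $\bar\phi:=\tau^*\phi\ne\phi$. Let $\mu\colon Z'\to Z$ be the normal double cover defined by $\sqrt{\phi\bar\phi}$, which is split if $\phi\bar\phi$ is a square in $\CC(Z)$. Let $S'\to Z'$ be the normal double cover defined by the square root of $\phi+\bar\phi+2\sqrt{\phi\bar\phi}$.

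Over a general point of $Z$, the points of $S'$ correspond to $\pm(\sqrt\phi+\sqrt{\bar\phi})$ and $\pm(\sqrt\phi-\sqrt{\bar\phi})$. The half-sums of one value of each kind are $\pm\sqrt\phi$ and $\pm\sqrt{\bar\phi}$. So the Weil restriction $X$ is the normalization of $Z$ in $\CC(S)$, and its involution is $\sigma$.

There is an equivariant birational morphism $\widetilde S\to X$, and $\sigma$ acts trivially on $H^*(\widetilde S,\QQ)$. So it acts trivially on $\IH^*(X,\QQ)$. By Proposition~\ref{weil}, $\sigma'$ acts trivially on $\IH^*(S',\QQ)$.

It remains to bound $\kappa(Z')$, and we may assume that $Z'$ is connected. Let $\pi\colon T\to Z$ be the quotient map and $A$ the nef $\QQ$-divisor with $\pi^*A=K_T$. Put $A'=\mu^*A$, so that $A'^2=K_T^2$. The divisor of $\phi\bar\phi$ on $Z$ is $\pi_*\mathrm{div}(\phi)$, so the branch curve of $\mu$ is contained in $\pi_*\Delta_T$. By Lemmas~\ref{lef} and~\ref{key},
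\[
K_{Z'}A'\le K_T\cdot\pi^*K_Z+K_T\Delta_T\le8\chi(\mo_Z)\le16 .
\]
If $\kappa(Z')\geq1$, the same bound holds for the canonical class of the minimal model of $Z'$.

By the Hodge index theorem, $Z'$ is not of general type once $K_T^2>256$. If $\kappa(Z')=1$, that canonical class is numerically $\theta F$ with $F$ an elliptic fiber and $\theta\ge1/42$. So $A'F\le672$. The images of these fibers in $Z$ lift to curves of $K_T$-degree at most $1344$ that cover $T$. For large $\chi$ they have self-intersection zero, and so they are the fibers of a fibration of genus at most $673$. Otherwise $\kappa(Z')\le0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\kappa(T)=1$, apply Lemma~\ref{pull} to the elliptic fibration of $T$. Let $\kappa(T)=2$.

If $|G|\ge3$, then $K_T^2\le3\chi$ by \eqref{vol}. By the last assertion of Theorem~\ref{tool}, $T$ has a fibration of bounded genus, and Lemma~\ref{pull} gives (i).

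If $|G|=2$, then $K_T^2\le4\chi$ by Lemma~\ref{key}. By Theorem~\ref{tool} and Proposition~\ref{tower}, either (ii) holds or $T$ has a fibration of genus at most $673$. In the latter case Lemma~\ref{pull} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Suppose that $\au(S)\neq1$. If $\chi<N$, then $K_S^2<9N$, and $S$ is covered by $5$-canonical curves of bounded genus. In case (i) it is covered by curves of genus at most $g_0$. A surface with $\kappa\le0$ is covered by curves of gonality at most two: rational curves, elliptic curves, or images of genus two curves under an isogeny. So in case (ii) the covering gonality of $S$ is at most $8$.

(b) By Lemma~\ref{pull}, the least genus of a fibration on $T$ also tends to infinity. Hence $\kappa(T)=2$, $|G|=2$ and $K_T^2/\chi\to4$. By Lemma~\ref{key}, $D(K_S-D)=o(\chi)$.

Put $t=K_SD/K_S^2\geq0$. The Hodge index theorem gives $D(K_S-D)\ge t(1-t)K_S^2$. Also $(1-t)K_S^2\ge K_SP\geq2K_T^2$, so $1-t$ is bounded away from zero. Hence $t\to0$ and $D^2=K_SD-D(K_S-D)=o(\chi)$. Since $K_S^2=8\chi+D^2$, the assertion follows.
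\end{proof}

\section{Examples}\label{sec:ex}

Unbounded families as in Theorem~\ref{main}(i) are given in \cite{Cai07,CL18,CL24}. The examples below are of type (ii), and the least genus of a fibration tends to infinity in each of them.

\begin{ex}[$Z$ rational]
Let $f,g$ be squarefree polynomials of degrees $2m,2n\ge4$ with nonzero constant terms. Let $S_1$ and $S_2$ be the double covers of $Z=\PP^1\times\PP^1$ given by
\[
u^2=xy\,f(x),\qquad v^2=xy\,g(y).
\]
The involution of $S_1$ belongs to the $\CC^*$-action $(u,y)\mapsto(tu,t^2y)$, so it acts trivially on cohomology. The same holds for $S_2$.

The normalized fiber product has eight nodes. They lie over the torus-fixed points of $Z$, and each is fixed by $\sigma\colon(u,v)\mapsto(-u,-v)$. By Proposition~\ref{weil}, $\sigma$ is numerically trivial on the minimal resolution $S$. The class $K_S$ is the pull-back of $\mo(m-1,n-1)$, and
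\[
q(S)=0,\qquad\chi(\mo_S)=(m-1)(n-1)+1,\qquad K_S^2=8\chi(\mo_S)-8 .
\]
Every moving curve has canonical degree at least $\min\{m,n\}-1$.
\end{ex}

\begin{ex}[$Z$ abelian]\label{ab}
Let $E$ be an elliptic curve, $\widetilde E\to E$ a connected \'etale double cover, and $C\to E$ a double cover branched at $2m$ points. Let $S_1\to E\times E$ be the double cover $(C\times\widetilde E)/(\ZZ/2\ZZ)$, and let $S_2$ be its image under the exchange of the factors. Their involutions are induced by a translation of $\widetilde E$, so they act trivially on cohomology.

The fiber product $Y$ is smooth and has a numerically trivial involution $\sigma$. Its canonical class is numerically the pull-back of $m(F_1+F_2)$, where $F_1,F_2$ are the fibers of the two projections. These surfaces are among those constructed in \cite[Section~4]{CLZ13}.
\end{ex}

\begin{ex}[$Z'$ connected]
In Example~\ref{ab}, the exchange of the factors lifts to an involution $\iota$ of $Y$ commuting with $\sigma$. In suitable local coordinates at a fixed point it exchanges the two coordinates. So $S=Y/\iota$ is smooth. It is the Weil restriction of the tower $S_1\to E\times E\to\Sym^2E$, and $\sigma$ is numerically trivial on it.

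The fixed curve of $\iota$ lies over the diagonal $\Delta$, and $2(F_1+F_2)-\Delta$ is nef. Hence for $m\ge3$ the surface $S$ is of general type, and every moving curve has canonical degree at least $(m-2)/2$. The involution descends to the minimal model of $S$, where it remains numerically trivial.
\end{ex}

\end{document}
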